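\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theoremintro}{Theorem}
\newtheorem*{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\divi}{div}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sO}{\mathcal{O}}

\title[Non-semicontinuity of minimal log discrepancies]{Non-semicontinuity of minimal log discrepancies in positive and mixed characteristic}
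\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{quote}
\textsc{Abstract.} We show that Ambro's conjecture on the lower semicontinuity of minimal log discrepancies is false in every positive characteristic. Our counterexamples are $\bQ$-factorial terminal varieties without boundary. They exist in each dimension $n\geq 4$ and each characteristic $p<n(n-1)/2$, so in particular on fourfolds in characteristics $2$, $3$ and $5$. We also give counterexamples in mixed characteristic, for every residue characteristic.
\end{quote}

\tableofcontents

\section{Introduction}
Minimal log discrepancies are the basic numerical measure of singularities in the minimal model program. The smaller the number $\mld(x;X)$, the worse the singularity of $X$ at $x$. Since singularities tend to get worse under specialization, Ambro conjectured in \cite{Amb99} that the function
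$$x\longmapsto \mld(x;X,\Delta)$$
is lower semicontinuous on the set of closed points of any pair $(X,\Delta)$. This is known as the \emph{LSC conjecture}. Much of its interest comes from a theorem of Shokurov: together with the ascending chain condition for minimal log discrepancies, it implies the termination of flips \cite{Sho04}.

The conjecture was formulated over the complex numbers, but its statement makes sense in any characteristic. The earlier results closest to ours are the following.
\begin{itemize}
\item \textbf{Characteristic $0$.} Semicontinuity holds in dimension at most three and for toric pairs \cite{Amb99}, on smooth varieties \cite{EMY03}, and on normal local complete intersections \cite{EM04}. It also holds for quotient singularities \cite{Nak16} and for klt hyperquotient singularities \cite{NS22}.
\item \textbf{Families.} A variant of the conjecture compares minimal log discrepancies on different fibers of a family. Nakamura and Shibata disproved this variant, along with precise inversion of adjunction \cite{NS24}. The original conjecture compares points of one and the same variety.
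\item \textbf{Wild quotients.} Discrepancies of linear quotients by $\bZ/p$ are computed in \cite{Yas19}. Non-linear quotients by $\bZ/p$ and by $\alpha_p$ provide terminal singularities that are not Cohen--Macaulay \cite{Tot19,Tot24,Pos25}. Posva also uses quotients by vector fields to construct locally stable families with non-$S_2$ special fibers \cite{Pos25}.
\end{itemize}

We prove that the original conjecture fails in every positive characteristic, already for terminal varieties with no boundary:

\begin{theoremintro}[Corollary \ref{cor:main}]\label{intro:main}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $n\geq 4$ satisfy $p<n(n-1)/2$. Then there is a $\bQ$-factorial terminal variety $X$ of dimension $n$ over $k$ on which $x\mapsto\mld(x;X)$ is not lower semicontinuous.
\end{theoremintro}

The examples are explicit, and we determine exactly the minimal log discrepancies involved.

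\begin{theoremintro}[Theorem \ref{thm:values}]\label{intro:values}
Choose integers $1\leq r_1,\dots,r_m\leq p-1$ and put
$$N=\sum_j r_j,\qquad S=\sum_j\frac{r_j(r_j+1)}{2}.$$
Assume that $S>p$. Then there are a $\bQ$-factorial terminal variety $X$, a finite purely inseparable morphism $\bA^{N+1}_k\to X$ of degree $p$, an irreducible curve $C\subset X$ and a point $o\in C$ such that
$$\mld(o;X)=\frac{2S}{p},\qquad \mld(x;X)=\frac{S}{p}+1\quad\text{for all closed } x\in C\setminus\{o\}.$$
\end{theoremintro}

In dimension four, the first dimension beyond Ambro's theorem, we get the examples below.
\begin{center}
\begin{tabular}{c|c|c|c|c}
$p$ & $(r_j)$ & transversal type along $C\setminus\{o\}$ & $\mld(x;X)$ & $\mld(o;X)$\\ \hline
$2$ & $(1,1,1)$ & $\frac12(1,1,1)$ & $5/2$ & $3$\\
$3$ & $(2,1)$ & $\frac13(1,2,1)$ & $7/3$ & $8/3$\\
$5$ & $(3)$ & $\frac15(1,2,3)$ & $11/5$ & $12/5$
\end{tabular}
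\end{center}

Here is the idea of the proof when every $r_j$ equals $1$. In that case $X$ is the quotient of $\Spec k[t,x_1,\dots,x_N]$ by the vector field
$$D=\sum_j (tx_j-x_j^2)\frac{\partial}{\partial x_j}.$$
It generates an action of $\mu_p$ for $t\neq 0$ and of $\alpha_p$ for $t=0$, as in the degenerations of Tate and Oort \cite{TO70}. The log discrepancy of a divisor gets divided by $p$ in the quotient precisely when the divisor is transverse to $D$. For $t\neq 0$ the leading term of $D$ is the Euler vector field, so a single blow-up of the $t$-axis produces a transverse divisor. At $t=0$ this term disappears. We show that every transverse divisor over the origin then has a much larger log discrepancy, and that the other divisors do not make up for the loss. The estimates treat one valuation at a time, so no resolution of $X$ is needed.

Quotients by quadratic vector fields of this kind, and the method of computing their discrepancies through the foliation, come from the work of Posva \cite{Pos25,PosFol}. We claim no novelty for the varieties with all $r_j=1$: what is new is the value of the minimal log discrepancy at the origin. Allowing $r_j>1$ lowers the dimension from $p+2$ to about $\sqrt{2p}$. This is the same gain that large Jordan blocks give in Yasuda's examples \cite{Yas19}.

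In the last section we carry out a similar construction with the group $\bZ/p$ over a ring of cyclotomic integers.

\begin{theoremintro}[Theorem \ref{thm:mixed}]\label{intro:mixed}
For every prime $p$ and every $n\geq p+2$ there is a normal $\bQ$-factorial scheme of dimension $n$, flat and projective over $\bZ[\zeta_p]$, on whose closed points the minimal log discrepancy is not lower semicontinuous.
\end{theoremintro}

Our examples say nothing about the conjecture over fields of characteristic $0$, and their dimension grows with $p$. We do not know the answers to the following.

\begin{question}
Consider pairs over an algebraically closed field of characteristic $p>0$.
\begin{enumerate}
\item Does the LSC conjecture hold once $p$ is large compared with the dimension? Does it hold for fourfolds if $p>5$?
\item Does it hold on strongly $F$-regular varieties?
\end{enumerate}
\end{question}

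\section{Preliminaries}

\subsection{Conventions and notations}
Except in Section \ref{section:mixed}, we work over an algebraically closed field $k$ of characteristic $p>0$. Varieties are integral.

Let $X$ be a normal variety, or a normal scheme of finite type over $\bZ$, with $K_X$ $\bQ$-Cartier. A \emph{divisor over $X$} is a prime divisor $E$ on a normal scheme $X'$ with a proper birational morphism $X'\to X$. We identify $E$ with its valuation $v$, normalized to have value group $\bZ$. The \emph{log discrepancy} $A_X(v)$ is $1$ plus the coefficient of $E$ in $K_{X'/X}$. The \emph{minimal log discrepancy} at a closed point $x$ is
$$\mld(x;X)=\inf\{A_X(v)\mid v\text{ is a divisor over $X$ with center }x\}.$$
This function is \emph{lower semicontinuous} if, for each real number $a$, the set $\{x\mid \mld(x;X)\leq a\}$ is closed in the space of closed points. For the remaining terminology see \cite{Kol13}.

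If $Y$ is regular at a closed point $y$, with regular parameters $f_1,\dots,f_n$, then the pair $(Y,\sum\divi f_i)$ is log canonical near $y$. Hence
\begin{equation}\label{eqn:snc}
A_Y(w)\geq w(f_1)+\dots+w(f_n)
\end{equation}
for every divisor $w$ over $Y$ with center $y$.

\subsection{Orders of differential forms}\label{section:forms}
Let $Y$ be a smooth $n$-dimensional variety, and let $w$ be a divisor over $Y$, realized by $E\subset Y'$. Near the generic point of $E$, both $Y'$ and $E$ are smooth. For a rational $i$-form $\alpha$ we denote by $\ord_w(\alpha)$ its order of vanishing along $E$ as a section of $\Omega^i_{Y'}(\log E)$. Directly from the definitions:
\begin{enumerate}
\item $\ord_w(df)\geq w(f)$ for every rational function $f$;
\item $\ord_w(\alpha\wedge\beta)\geq\ord_w(\alpha)+\ord_w(\beta)$;
\item if $\Omega$ generates $\omega_Y$, then $\ord_w(\Omega)=A_Y(w)$.
\end{enumerate}

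\subsection{Quotients by vector fields}
Let $Y=\bA^n_k$ and $K=k(Y)$. Let $D$ be a non-zero $k$-derivation of $k[Y]$ with $D^p\in K\cdot D$. Its kernel $K_0\subset K$ is a subfield of index $p$. We put
$$X=\Spec\,(k[Y]\cap K_0),\qquad q\colon Y\to X.$$
The variety $X$ is normal, and $q$ is a finite universal homeomorphism. The pullback of a Weil divisor $B$ on $X$ is the divisor of some $f\in K$, and then $pB$ is the divisor of $f^p\in K_0$. In particular $X$ is $\bQ$-factorial.

We need two standard facts, due to Rudakov--Shafarevich \cite{RS76}; see \cite{Eke87} for arbitrary dimension. Let $Y'$ be a normal model of $K$ and let $q'\colon Y'\to X'$ be its quotient by $D$.
\begin{itemize}
\item If $Y'$ is smooth at $y$, and $D$ is regular and non-zero at $y$, then $X'$ is smooth at $q'(y)$.
\item If $\divi(D)$ denotes the divisor of zeros and poles of $D$ on $Y'$, then
\begin{equation}\label{eqn:RS}
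K_{Y'}\sim q'^*K_{X'}+(p-1)\divi(D).
\end{equation}
\end{itemize}

Taking quotients and taking normalizations in $K$ are inverse operations on normal models. So the divisors $w$ over $Y$ correspond bijectively to the divisors $v$ over $X$. We have $w|_{K_0}=e\cdot v$, where $e\in\{1,p\}$ is the ramification index. The next lemma restates the usual discrepancy formula for quotients by $1$-foliations (compare \cite{PosFol}) in the form that we will use.

\begin{lemma}\label{lemma:formula}
Assume that the zero locus of $D$ has codimension at least two in $Y$. Let $w,v,e$ be as above. Then the minimum
$$s=\min_{f\in K^\times}\big(w(Df)-w(f)\big)$$
exists, and the following hold.
\begin{enumerate}
\item $e\cdot A_X(v)=A_Y(w)-(p-1)s$.
\item If $e=p$, then $w(Df)=w(f)+s$ for every $f$ with $p\nmid w(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $u$ be a uniformizer of the valuation ring $\sO_w$. Write $D=u^\mu D'$, where $D'$ preserves $\sO_w$ and $D'(\sO_w)\not\subset(u)$. If $f=u^ag$ with $g$ a unit, then
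\begin{equation}\label{eqn:logder}
\frac{Df}{f}=a\frac{Du}{u}+\frac{Dg}{g},\qquad w\Big(\frac{Dg}{g}\Big)\geq\mu.
\end{equation}

Suppose that $D'u\in(u)$. Then $D'$ induces a non-zero derivation of the residue field of $w$, which kills the residue field of $v$. The residue extension is thus non-trivial, so $e=1$. Moreover $D'g$ is a unit for some unit $g$, so \eqref{eqn:logder} gives $s=\mu$.

Suppose instead that $D'u$ is a unit. Then \eqref{eqn:logder} shows that $s=\mu-1$, and that the minimum is attained whenever $p\nmid a$. In particular the valuations of non-zero elements of $K_0$ are divisible by $p$, so $e=p$. This proves (2).

Now realize $w$ on a proper birational model $Y'\to Y$, with quotient $X'\to X$. By hypothesis the divisor $\divi(D)$ on $Y'$ is exceptional over $Y$. As $K_Y\sim 0$ and $K_X\sim_\bQ0$, formula \eqref{eqn:RS} says that the exceptional $\bQ$-divisors $q'^*K_{X'/X}$ and $K_{Y'/Y}-(p-1)\divi(D)$ are $\bQ$-linearly equivalent. Hence they are equal, and
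$$e\,(A_X(v)-1)=A_Y(w)-1-(p-1)\mu.$$
Substituting $(e,\mu)=(1,s)$ or $(p,s+1)$ gives (1).
\end{proof}

\section{Counterexamples in characteristic $p$}

\subsection{The construction}
Let $1\leq r\leq p-1$. Consider the $k[t]$-linear derivation $T$ of $k[t,y_0,\dots,y_r]$ given by
$$Ty_i=it\,y_i+y_{i+1}\qquad(0\leq i\leq r),$$
where $y_{r+1}=0$. On linear forms it is triangular, with distinct eigenvalues $0,t,\dots,rt$. So there are eigenvectors
\begin{equation}\label{eqn:eigen}
z_i\in y_i+\sum_{l>i}k[t^{\pm1}]\,y_l,\qquad Tz_i=it\,z_i,
\end{equation}
and consequently $T^p=t^{p-1}T$. The derivation $T$ induces a vector field $D$ on $\bA^1_t\times\bP^r$. We will use the two systems of affine coordinates $x_i=y_i/y_0$ and $\xi_i=y_i/y_r$, in which
\begin{equation}\label{eqn:D}
Dx_i=(it-x_1)x_i+x_{i+1},\qquad D\xi_i=(i-r)t\,\xi_i+\xi_{i+1}.
\end{equation}
Here $x_0=\xi_r=1$ and $x_{r+1}=\xi_{r+1}=0$.

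\begin{notation}\label{notation:main}
Fix integers $1\leq r_1,\dots,r_m\leq p-1$. Let $N=\sum r_j$ and $S=\sum r_j(r_j+1)/2$, and assume that $S>p$. We let
$$Y=\bA^1_t\times\bA^{r_1}\times\dots\times\bA^{r_m}\ \subset\ \bA^1_t\times\bP^{r_1}\times\dots\times\bP^{r_m}$$
be the chart on which $y_0\neq0$ in every factor. We let $D$ be the vector field that kills $t$ and is given by \eqref{eqn:D} on each factor. It satisfies $D^p=t^{p-1}D$, and we denote its quotient by $q\colon Y\to X$. Finally, $C\subset X$ is the image of the $t$-axis and $o\in C$ is the image of the origin.
\end{notation}

We call the factors $\bA^{r_j}$ the \emph{blocks}, and we omit the index $j$ when a formula involves only one block. The assumption $S>p$ forces $N\geq 2$. We will use the inequalities
\begin{equation}\label{eqn:numerics}
N\geq\frac{2S}{p},\qquad S+2-p\geq\frac{2S}{p}.
\end{equation}
The first holds because $r_j+1\leq p$. In the second, the difference of the two sides is $(p-2)(S/p-1)$.

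\subsection{Singularities away from the origin}

\begin{proposition}\label{prop:away}
The zero locus of $D$ has codimension $N$ in $Y$. The variety $X\setminus\{o\}$ is terminal, and $\mld(x;X)=S/p+1$ for every closed point $x\in C\setminus\{o\}$.
\end{proposition}
\begin{proof}
At a zero of $D$ with $t=0$ we have $x_{i+1}=x_1x_i$ for $1\leq i\leq r$ in each block. This gives $x_1^{r+1}=0$, so the point is the origin. Thus $X$ is smooth along $\{t=0\}\setminus\{o\}$.

Over $t\neq0$ we use the eigenvectors \eqref{eqn:eigen}. Choose an index $0\leq l\leq r$ in each block, and consider the chart of $\bG_m\times\prod\bP^{r_j}$ on which the chosen $z_l$ are non-zero. Its coordinates are $t$ and the $z_i/z_l$ with $i\neq l$, and
$$D(z_i/z_l)=(i-l)\,t\,z_i/z_l.$$
So on this chart $D$ vanishes exactly along the $t$-axis, and its kernel is spanned by the monomials of weight divisible by $p$. The quotient of the chart is therefore $\bG_m\times V$, where $V$ is the affine toric variety defined by the positive orthant and the lattice
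$$\bZ^N+\bZ\cdot\tfrac1p\,(i-l)_{i\neq l}.$$
The varieties $\bG_m\times V$ cover $X\cap\{t\neq0\}$.

Toric resolutions exist in every characteristic, so the discrepancies of $V$ can be read off from the lattice. If $a$ is prime to $p$, then in each block the numbers $a(i-l)$ represent $r$ distinct non-zero classes modulo $p$. Hence a lattice point of the orthant that is not in $\bZ^N$ lies in the interior, and the sum of its coordinates is at least $S/p$. In particular the standard basis vectors are primitive, and the log discrepancy of a toric divisor is the sum of the coordinates of its primitive vector. Since $S/p>1$, the variety $V$ is terminal.

The curve $C\setminus\{o\}$ is the product of $\bG_m$ with the vertex of $V$, in the chart where $l=0$ in every block. There the bound $S/p$ is attained for $a=1$. Interior points of $\bZ^N$ have coordinate sum at least $N>S/p$. So the minimal log discrepancy of $V$ at its vertex is $S/p$, and the factor $\bG_m$ adds $1$.
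\end{proof}

\subsection{Straightening the vector field}
To study the origin we express the volume form
$$\Omega=dt\wedge\bigwedge_{\text{blocks}}dx_1\wedge\dots\wedge dx_r$$
in terms of first integrals of $D$. Recall that $K=k(Y)$ and that $K_0=k(X)$ is the kernel of $D$.

We start from any pair $h,\rho\in K$ such that
\begin{equation}\label{eqn:slice}
h=1+t\rho\neq0,\qquad Dh=th,\qquad D\rho=h.
\end{equation}
Such a pair exists. Indeed, by \eqref{eqn:D} the function
\begin{equation}\label{eqn:h0}
h_0=(1-t\xi_{r-1})^{-1},
\end{equation}
formed from the first block, satisfies $Dh_0=th_0$, and we can take $\rho=(h_0-1)/t$. Given $h$ and $\rho$, we define in each block
$$\eta_i=h^{r-i}\xi_i,\qquad c_i=\sum_{l=i}^r\eta_l\,\frac{(-\rho)^{l-i}}{(l-i)!}\qquad(0\leq i\leq r).$$
The factorials are invertible because $r<p$. Note that $c_r=1$.

\begin{lemma}\label{lemma:straight}
The functions $c_i$ belong to $K_0$, and
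\begin{equation}\label{eqn:taylor}
\eta_i=\sum_{l=i}^r c_l\,\frac{\rho^{l-i}}{(l-i)!}.
\end{equation}
Put $\kappa_i=h^{-1}\big(c_{i+1}-(r-i)\,t\,c_i\big)$ for $0\leq i<r$. Then
\begin{equation}\label{eqn:volume}
\Omega=\pm\, h^{-S}\,dt\wedge\bigwedge_{\text{blocks}}\Big(x_r^{r+1}\bigwedge_{i=0}^{r-1}(dc_i+\kappa_i\,d\rho)\Big).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eqn:D} and \eqref{eqn:slice}, the derivation $h^{-1}D$ sends $\rho$ to $1$, sends $\eta_i$ to $\eta_{i+1}$ for $i<r$, and kills $\eta_r$. Applying it to $c_i$ gives a telescoping sum equal to $0$. Formula \eqref{eqn:taylor} follows from the definition of the $c_i$ by the binomial theorem.

Now view $c_i$ as a polynomial in $t$, $\rho$ and the $\xi_l$. Its partial derivative with respect to $\rho$ is
$$-c_{i+1}+\frac th\sum_{l=i}^r(r-l)\,\eta_l\frac{(-\rho)^{l-i}}{(l-i)!}
=-c_{i+1}+\frac th\big((r-i)c_i+\rho\,c_{i+1}\big)=-\kappa_i.$$
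Therefore, modulo $dt$,
$$dc_i+\kappa_i\,d\rho\equiv\sum_{l=i}^{r-1}h^{r-l}\frac{(-\rho)^{l-i}}{(l-i)!}\,d\xi_l.$$
This is a triangular system with determinant $h^{r(r+1)/2}$. We conclude with the change of charts on $\bP^r$, namely $dx_1\wedge\dots\wedge dx_r=\pm x_r^{r+1}\,d\xi_0\wedge\dots\wedge d\xi_{r-1}$.
\end{proof}

\subsection{The minimal log discrepancy at the origin}

\begin{proposition}\label{prop:lower}
Every divisor $v$ over $X$ with center $o$ satisfies $A_X(v)\geq 2S/p$.
\end{proposition}
\begin{proof}
Let $w$ be the corresponding divisor over $Y$. Its center is the origin. Let $e$ and $s$ be as in Lemma \ref{lemma:formula}, which applies by Proposition \ref{prop:away}. Since $t\in K_0$, we have $w(t)\geq e$. We distinguish three cases.

\medskip
\emph{Case 1: $s\leq0$.} We claim that $w(x_i)\geq e$ for $1\leq i\leq r$ in every block. This is clear if $e=1$. If $e=p$ and the claim fails, let $i$ be the largest index in some block with $0<w(x_i)<p$. Lemma \ref{lemma:formula}(2) gives $w(Dx_i)=w(x_i)+s\leq w(x_i)$. But both terms of $Dx_i=(it-x_1)x_i+x_{i+1}$ have valuation greater than $w(x_i)$, a contradiction. Now \eqref{eqn:snc} and \eqref{eqn:numerics} give
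$$A_X(v)\geq \frac{A_Y(w)}{e}\geq N+1>\frac{2S}{p}.$$

\medskip
\emph{Case 2: $s\geq e$.} From $Dh_0=th_0$ we get $w(t)\geq s$. The relation $\xi_{i+1}=D\xi_i+(r-i)t\xi_i$ then gives $w(\xi_{i+1})\geq w(\xi_i)+s$. As $x_i=\xi_i/\xi_0$, we obtain $w(x_i)\geq is$. By \eqref{eqn:snc} we have $A_Y(w)\geq(S+1)s$. Using \eqref{eqn:numerics} again,
$$A_X(v)\geq(S+2-p)\,\frac se\geq\frac{2S}{p}.$$

\medskip
\emph{Case 3: $e=p$ and $1\leq s\leq p-1$.} In this case $w(t)\geq p>s$. We first adapt the pair $(h,\rho)$ to the valuation.

\begin{claim}\label{claim:slice}
There is a pair $(h,\rho)$ as in \eqref{eqn:slice} with $w(h)=0$ and $w(\rho)=-s$.
\end{claim}
Indeed, if $u$ is a uniformizer for $w$, then $1,u,\dots,u^{p-1}$ is a basis of $K$ over $K_0$. Write $h_0=a+b$ with $a\in K_0$ and $b\in\sum_{i=1}^{p-1}K_0u^i$. Then $Db=th_0$, so $b\neq0$. The non-zero terms of $b$ have distinct valuations, all prime to $p$, so $p\nmid w(b)$. Lemma \ref{lemma:formula}(2) gives
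$$w(b)=w(h_0)+w(t)-s>w(h_0).$$
Hence $w(a)=w(h_0)$, and the functions $h=h_0/a$ and $\rho=b/(ta)$ prove the claim.

We apply Lemma \ref{lemma:straight} to this pair. In each block put
$$n_i=\min\{w(c_i),w(c_{i+1})\}\quad(0\leq i<r),\qquad n_r=w(c_r)=0.$$
These numbers are finite, since $c_i=c_{i+1}=0$ would make \eqref{eqn:volume} vanish. They are divisible by $p$, since $c_i\in K_0$. By Section \ref{section:forms} we have
$$\ord_w(dc_i)\geq n_i,\qquad\ord_w(\kappa_i\,d\rho)\geq n_i-s,\qquad \ord_w(dt)\geq p.$$
When we expand the whole product \eqref{eqn:volume}, the form $d\rho$ occurs at most once in each non-zero term. Therefore
\begin{equation}\label{eqn:estimate}
A_Y(w)=\ord_w(\Omega)\geq p-s+\sum_{\text{blocks}}\ \sum_{i=0}^r\big(n_i+w(x_r)\big).
\end{equation}

Let us estimate the contribution of one block. In the expansion $\eta_0=\sum_ic_i\rho^i/i!$, the valuations $w(c_i)-is$ of the non-zero terms are pairwise incongruent modulo $p$, because $p\nmid s$ and $r<p$. So each of them is at least $w(\eta_0)=w(\xi_0)=-w(x_r)$. Since $s>0$, it follows that the integers
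$$\gamma_i=n_i+w(x_r)-is\qquad(0\leq i\leq r)$$
are non-negative. They are also pairwise incongruent modulo $p$, hence distinct, so their sum is at least $r(r+1)/2$. This gives
$$\sum_{i=0}^r\big(n_i+w(x_r)\big)\geq(s+1)\,\frac{r(r+1)}{2}.$$
Thus \eqref{eqn:estimate} becomes $A_Y(w)\geq p-s+(s+1)S$. By Lemma \ref{lemma:formula}(1),
$$p\,A_X(v)\geq p-s+(s+1)S-(p-1)s=2S+(s-1)(S-p)\geq2S.$$
The three cases cover all possibilities, so the proposition is proved.
\end{proof}

\begin{proposition}\label{prop:upper}
There is a divisor $v$ over $X$ with center $o$ and $A_X(v)=2S/p$.
\end{proposition}
\begin{proof}
Take $h=h_0$ as in \eqref{eqn:h0}. In the first block we then have $\rho=\eta_{r-1}$, so $c_{r-1}=0$ and $\kappa_{r-1}=h^{-1}$. Let $f_1,\dots,f_{N-1}$ be the remaining functions $c_i$ with $i<r$, taken from all the blocks. By \eqref{eqn:taylor} we have $K=k(t,\rho,f_1,\dots,f_{N-1})$. These $N+1$ generators are therefore algebraically independent, and $K_0=k(t,\rho^p,f_1,\dots,f_{N-1})$.

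Let $w$ be the monomial valuation in these generators with
$$w(t)=p,\qquad w(\rho)=-1,\qquad w(f_l)=0.$$
It is the valuation of a toric divisor, and $w(h)=0$. By \eqref{eqn:taylor} we have $w(\eta_i)=i-r$, so $w(x_i)=i$ in every block. Hence the center of $w$ on $Y$ is the origin. The description of $K_0$ shows that $e=p$. From $D\rho=h$ and Lemma \ref{lemma:formula}(2) we get $s=1$.

Formula \eqref{eqn:volume} now reads
$$\Omega=\pm\,h^{-S-1}\Big(\prod_{\text{blocks}}x_r^{r+1}\Big)\,dt\wedge d\rho\wedge df_1\wedge\dots\wedge df_{N-1}.$$
The wedge product of the logarithmic differentials of toric coordinates has order $0$ along a toric divisor. So $A_Y(w)=2S+p-1$, and Lemma \ref{lemma:formula}(1) gives $pA_X(v)=2S$.
\end{proof}

\begin{theorem}\label{thm:values}
In the situation of Notation \ref{notation:main}, the variety $X$ is $\bQ$-factorial and terminal of dimension $N+1$. For every closed point $x\in C\setminus\{o\}$ we have
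$$\mld(o;X)=\frac{2S}{p}>\frac Sp+1=\mld(x;X).$$
In particular the minimal log discrepancy is not lower semicontinuous on $X$.
\end{theorem}
\begin{proof}
The two values are given by Propositions \ref{prop:away}, \ref{prop:lower} and \ref{prop:upper}. As $X\setminus\{o\}$ is terminal and $2S/p>1$, the whole of $X$ is terminal. The set of closed points with minimal log discrepancy at most $S/p+1$ contains those of $C\setminus\{o\}$ but not $o$, so it is not closed.
\end{proof}

\begin{corollary}\label{cor:main}
If $n\geq4$ and $p<n(n-1)/2$, then the LSC conjecture fails on some $\bQ$-factorial terminal variety of dimension $n$ over $k$.
\end{corollary}
\begin{proof}
We have to choose the $r_j$ so that $N=n-1$ and $S>p$. If $p>N$, take a single block of size $N$, which gives $S=n(n-1)/2$. If $p\leq N$, take one block of size $p-1$ and $N-p+1$ blocks of size $1$. For $p=2$ this gives $S=N\geq3$, and for $p\geq3$ it gives $S\geq p(p-1)/2+1>p$.
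\end{proof}

\begin{remark}
The jump can be arbitrarily large in each characteristic. If all the blocks have size $p-1$, then $S=Np/2$. With $n=\dim X\geq 4$, the minimal log discrepancy is then $(n+1)/2$ along $C\setminus\{o\}$ and $n-1$ at $o$.
\end{remark}

\section{Counterexamples in mixed characteristic}\label{section:mixed}
We now replace the parameter $t$ by a prime element above $p$, and the vector field by an automorphism of order $p$. We only treat blocks of size one. For $p=2$ the automorphism below is the inversion of $\bG_m$ in the coordinate $1+x$, whose quotients in characteristic $2$ were studied by Totaro \cite{Tot19}. The way we compute discrepancies from the ramification of divisors follows \cite{Tot24}.

\begin{notation}\label{notation:mixed}
Let $\zeta$ be a primitive $p$-th root of unity and let $\Lambda=\bZ[\zeta]$. The element $\lambda=\zeta-1$ generates the unique prime of $\Lambda$ above $p$. The formula
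$$\sigma(x)=\frac{\zeta x}{1+x}$$
defines an automorphism of $\bP^1_\Lambda$. It has order $p$, because the function $z=x/(\lambda-x)$ satisfies $\sigma(z)=\zeta z$. Fix $N>p$, let $\sigma$ act diagonally on $Y=(\bP^1_\Lambda)^N$, and let $X=Y/\langle\sigma\rangle$. We denote by $C\cong\Spec\Lambda$ the image of the section $x_1=\dots=x_N=0$, and by $o$ the point of $C$ above $p$.
\end{notation}

The fixed locus of $\sigma$ is given by the equations $x_j(\lambda-x_j)=0$, so it has codimension $N\geq2$. Thus $X$ is normal and $\bQ$-factorial, and $Y\to X$ is \'etale in codimension one. Let $w$ be a divisor over $Y$ lying above a divisor $v$ over $X$, with ramification index $e$. If the different has valuation $\delta$, the Hurwitz formula gives
\begin{equation}\label{eqn:hurwitz}
e\,(A_X(v)-1)=A_Y(w)-1-\delta.
\end{equation}

\begin{lemma}\label{lemma:wild}
Assume that the residue field of $w$ has characteristic $p$, and that $\sigma$ fixes $w$ and acts trivially on this field. Then there is an integer $s\geq1$ with the following properties.
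\begin{enumerate}
\item $e\cdot A_X(v)=A_Y(w)-(p-1)s$.
\item $w(\sigma(f)/f-1)\geq s$ for every non-zero rational function $f$.
\item If $e=p$, then the class of $\sigma(f)/f-1$ modulo elements of valuation greater than $s$ depends only on $w(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The extension $\sO_v\subset\sO_w$ is finite of degree $p$. Either $e=p$, or $e=1$ and the residue extension is purely inseparable of degree $p$. So $\sO_w=\sO_v[u]$, where $u$ is a uniformizer in the first case and a lift of a generator of the residue extension in the second. Put $\mu=w(\sigma(u)-u)\geq1$. Then $w(\sigma(g)-g)\geq\mu$ for all $g\in\sO_w$, and we get the same number $\mu$ from any generator of $\langle\sigma\rangle$. The different is generated by $\prod_{l=1}^{p-1}(u-\sigma^l(u))$ \cite[III, \S6]{Ser79}, so $\delta=(p-1)\mu$.

If $e=1$, take $s=\mu$. There is an invariant uniformizer, which gives (2).

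If $e=p$, take $s=\mu-1$, the valuation of $\theta=\sigma(u)/u-1$. The residue class of $\sigma(u)/u$ is a $p$-th root of unity in characteristic $p$, so it equals $1$ and $s\geq1$. Writing $f$ as a power of $u$ times a unit, we see that $\sigma(f)/f-1$ is congruent to $w(f)\,\theta$ modulo elements of valuation greater than $s$. This gives (2) and (3).

In both cases (1) follows from \eqref{eqn:hurwitz}.
\end{proof}

\begin{theorem}\label{thm:mixed}
In the situation of Notation \ref{notation:mixed}, every closed point $x\in C\setminus\{o\}$ satisfies
$$\mld(x;X)\leq\frac Np+1<\frac{2N}{p}\leq\mld(o;X).$$
In particular the minimal log discrepancy is not lower semicontinuous on $X$.
\end{theorem}
\begin{proof}
Let $x$ lie over a prime of $\Lambda$ that does not divide $p$, with uniformizer $\pi$. At the point of $Y$ above $x$, the functions $z_j=x_j/(\lambda-x_j)$ and $\pi$ are regular parameters. Let $w$ be the monomial valuation with $w(z_j)=1$ and $w(\pi)=p$, so that $A_Y(w)=N+p$. Its residue field is generated over that of $x$ by the invariant functions $z_j/z_1$ and $\pi/z_1^p$. Hence $w$ is totally and tamely ramified, with $e=p$ and $\delta=p-1$. By \eqref{eqn:hurwitz} we get $A_X(v)=N/p+1$. This proves the first inequality.

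Now let $v$ be any divisor over $X$ with center $o$, and let $w$ lie above it. The center of $w$ is the closed point with regular parameters $\lambda,x_1,\dots,x_N$. If the inertia group of $w$ is trivial, then $A_X(v)=A_Y(w)\geq N+1>2N/p$. Otherwise let $s$ be as in Lemma \ref{lemma:wild}. We have
$$\frac{\sigma(z_j)}{z_j}-1=\lambda,\qquad\frac{\sigma(x_j)}{x_j}-1=\frac{\lambda-x_j}{1+x_j}.$$
So $w(\lambda)\geq s$ and $w(x_j)\geq s$ for all $j$. If $s\geq e$, then \eqref{eqn:snc} gives
$$A_X(v)\geq(N+2-p)\,\frac se\geq N+2-p\geq\frac{2N}{p}.$$

There remains the case $e=p$ and $1\leq s<p$. Since $\lambda$ is invariant, $w(\lambda)\geq p>s$. Therefore $\sigma(x_j)/x_j-1$ is congruent to $-x_j$ modulo elements of valuation greater than $s$. By Lemma \ref{lemma:wild}(3), if $w(x_i)=w(x_j)=s$ then $w(x_i-x_j)>s$. After a linear change of the parameters $x_j$, at most one of them has valuation $s$, and the others have valuation at least $s+1$. So \eqref{eqn:snc} gives $A_Y(w)\geq p+N(s+1)-1$, and
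$$p\,A_X(v)\geq p+N(s+1)-1-(p-1)s=2N+(s-1)(N-p+1)\geq2N.$$
This proves the last inequality. Finally, the closed points of $C\setminus\{o\}$ are dense in $C$, so semicontinuity fails at $o$.
\end{proof}

\end{document}
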